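\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{\bf The classification of non-local chiral CFT with $c=1$, and of finite index with $c>1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible, relatively local extensions of the Virasoro net with $c=1$ whose character converges. Nothing is assumed about the index or the sectors that occur. There are three families, governed by a spin, a discrete group of isometries of the line, and an anomaly-free finite subgroup of $SO(4)$. In particular Xu's spectrum condition always holds, which completes the classification of local conformal nets with $c=1$. For $c>1$ we prove Rehren's conjecture that all non-vacuum sectors have infinite dimension. Hence there are no proper irreducible extensions of finite index.
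\end{abstract}

\section{Introduction}

The fields on the boundary of a two-dimensional conformal field theory form a chiral net $B$. This net need not be local, but it is local relative to the net $A=\Vir_c$ of the stress-energy tensor. For completely rational $A$, Longo and Rehren showed that such extensions $A\subset B$ are equivalent to Haag dual boundary theories \cite{LR}. Kawahigashi, Longo, Pennig and Rehren then classified the irreducible extensions for $c<1$ by pairs of $A$-$D$-$E$ graphs with marked vertices \cite{KLPR}. Their method rests on complete rationality, which fails for $c\ge1$.

The known results for $c\geq 1$ concern local extensions. For $c=1$, Carpi \cite{Ca} and Xu \cite{Xu} classified those of compact type, meaning that the vacuum representation of $B$ is a direct sum of finite-dimensional sectors of $A$. Xu went on to classify the local nets satisfying a \emph{spectrum condition}, and conjectured that this condition always holds. The conjecture is listed as open, even for completely rational nets, in \cite{CGG}. That paper and \cite{GR} treat rational vertex operator algebras with $c=1$, and Eberhardt and Levine \cite{EL} classify modular invariant two-dimensional theories with $c=1$ and discrete spectrum. For $c>1$, Rehren \cite{Re} conjectured that every sector of lowest weight $h>0$ has infinite dimension. Carpi \cite{Ca} proved this for $h\ge(c-1)/24$ and $c$ in a set containing $[2,\infty)$.

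Here we carry the classification of \cite{KLPR} beyond $c<1$. For $c>1$ we prove Rehren's conjecture, so the only irreducible extension of finite index or of compact type is the trivial one (Theorem \ref{big}). For $c=1$ we classify, with complete invariants, all irreducible extensions for which $e^{-\beta L_0}$ is of trace class for all $\beta>0$ (Theorem \ref{main}). This includes those of compact type, but most of the list is not of compact type. Xu's conjecture follows (Corollary \ref{local}). Together with \cite{KLPR}, the extensions of compact type are now known for every $c$.

The trace class condition cannot be dropped at $c=1$ (Remark \ref{wild}). We do not classify extensions of infinite index for $c>1$; they include all other local conformal nets with that central charge.

Our substitute for rationality is a pair of trace inequalities (Sect.\ 2). They express Cardy's closed channel positivity \cite{Cardy}, but we derive them from modular theory, without assuming that a bulk theory exists. Related uses of modular theory and of spatial positivity appear in \cite{BDL} and \cite{BCM}. The first inequality settles $c>1$ (Sect.\ 3). For $c=1$ (Sect.\ 4) we apply both to the monodromy operators of Fredenhagen, Rehren and Schroer \cite{FRS}, with a gap argument in the manner of Hartman, Keller and Stoica \cite{HKS}. Several of the resulting models are familiar as boundary states of the free boson; see for example \cite{GaRe}. The last section lists their vacuum Hilbert spaces.

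\section{Traces of non-local extensions}

Let $A=\Vir_c$, let $I=\{e^{i\vartheta}:0<\vartheta<\pi\}$, and put $N=A(I)$. Hilbert spaces are separable. Every representation $\pi$ of $A$ carries an inner positive energy projective representation $u_\pi$ of the covering of the diffeomorphism group \cite{DFK,We}. The irreducible ones are the lowest weight representations $L(c,h)$ \cite[Prop.\ 2.1]{Ca}. We regard $\pi$ as an $N$-$N$ bimodule, with $A(I')$ providing the right action. Bimodule maps are the same as intertwiners in two cases: for representations of finite dimension \cite{GL}, and for $c=1$, because $\Vir_1$ is strongly additive \cite{Xu}.

An \emph{extension} of $A$ consists of a representation $\pi$ on $\cH$, a net of von Neumann algebras $B(J)$ on the intervals of the universal cover of the circle, and a unit vector $\Omega$. We require that
\[
\pi(A(J))\subset B(J)\subset\pi(A(J'))',
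\]
that $B$ is M\"obius covariant under $u_\pi$, and that $\Omega$ is M\"obius invariant and is cyclic and separating for each $B(J)$. Put $M=B(I)$, and let $\iota:N\to M$ be the inclusion. The extension is \emph{irreducible} if $N'\cap M=\mathbb C$. It is of \emph{trace class} if $\Tr e^{-\beta L_0}<\infty$ for all $\beta>0$. Isomorphisms of extensions are the identity on $A$.

Let $\Delta$ be the modular operator of $(M,\Omega)$, and let $j$ denote conjugation by the modular conjugation. By Haag duality, the projection $e_A$ onto $\overline{N\Omega}$ implements a faithful normal expectation $E:M\to N$. For $a\in N$ we have $j(\pi(a))=\pi(j(a))$, since both sides commute with $M$ and agree on $\Omega$. So $\pi$ is the bimodule $L^2(M)$. We also write $\theta$ for its sector, the dual canonical endomorphism.

Call $x\in M$ \emph{localized} if it commutes with $\pi(A(I_0'))$ for some interval $I_0$ with closure in $I$. By covariance, the localized elements form a dense $*$-subalgebra of $M$. There is a converse.

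\begin{lemma}\label{crit}
Let $N\subset M$ have a faithful normal expectation. Suppose that the bimodule $L^2(M)$ is a representation $\pi$ of $A$, and that the localized elements are dense in $M$. If $c=1$ or $d(\pi)<\infty$, then $N\subset M$ comes from an extension.
\end{lemma}

\begin{proof}
The sub-bimodule $L^2(N)$ is a copy of the vacuum representation. Its vacuum vector $\Omega$ is invariant, cyclic and separating. Let $x$ be localized in $I_0$, and let $g$ be a M\"obius transformation with $g\bar I_0\subset I$. Near $\bar I_0$, $g$ agrees with a diffeomorphism supported in $I$. Hence $u_\pi(g)=\pi(a)\pi(b)$ with unitaries $a\in N$ and $b\in A(I_0')$, and $\Ad u_\pi(g)(x)=\Ad\pi(a)(x)\in M$. It follows that $B(gI)=\Ad u_\pi(g)(M)$ is well defined and isotonous. The other properties follow by covariance.
\end{proof}

For $c=1$ the bimodule determines $\pi$, so an irreducible extension is determined by the inclusion $N\subset M$.

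The lemma also produces new extensions. Let $\rho$ be a DHR endomorphism of finite dimension localized inside $I$, and assume $c=1$ or $d(\pi)<\infty$. The bimodule of $\iota\rho$ is the representation $\pi\circ\rho\circ j\rho j$, and localized elements remain localized. So $\iota\rho$ and each of its subsectors define extensions, whose dual canonical endomorphisms lie in $\bar\rho\theta\rho$.

The next lemma is a form of Frobenius reciprocity, as in \cite{ILP}.

\begin{lemma}\label{frob}
Let $\kappa_1,\kappa_2:P\to M$ be embeddings of a factor, with $\kappa_2(P)\subset M$ irreducible and with expectation. Then every bimodule map $L^2(P)\to{}_{\kappa_1}L^2(M)_{\kappa_2}$ is left multiplication by an element of $\Hom(\kappa_2,\kappa_1)$.
\end{lemma}

\begin{proof}
We may assume that the map $v$ is isometric. Then $y\mapsto v^*yv$ is a normal expectation of $M'$ onto the right action of $P$. By irreducibility there is only one such expectation. So, for a vector $\Omega\in L^2(P)$ that is cyclic and separating for $M$, the map $y\Omega\mapsto yv\Omega$ is an isometry commuting with $M'$. This is the required element of $M$.
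\end{proof}

Suppose that $P\subset M$ is irreducible with expectation. By the lemma, the automorphisms of $P$ whose bimodules occur in $L^2(M)$ are implemented by unitaries of $M$. They occur once each, and their classes form a subgroup of $\mathrm{Out}\,P$. If they exhaust $L^2(M)$, then $M$ is a cocycle crossed product of $P$ by this subgroup.

Let $\mathcal P_n$ be the natural cone of $M\otimes M_n(\mathbb C)$. It is self-dual, and it is the closure of the set of matrices $(\Delta^{1/4}x_{ik}\Omega)$ with $(x_{ik})\ge0$. We call an operator $S$ on $\cH$ \emph{completely positive} (CP) if $S\otimes1$ preserves every $\mathcal P_n$. Products, positive combinations and weak limits of CP operators are CP. We shall use the following criterion.
\begin{quote}
$(*)$ Suppose $S=S^*$ and $Sx\Omega=\phi(x)\Omega$ on a dense $*$-subalgebra of $M$, where $\phi$ is a completely positive map into $M$. Then $S$ is CP.
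\end{quote}
Indeed, $S$ commutes with the Tomita operator, and hence with $\Delta$.

\begin{proposition}\label{trace}
Let $B$ be a trace class extension, and let $\Phi$ be a self-adjoint CP operator commuting with $\pi(A)$. Put $Z(\beta)=\Tr(\Phi e^{-\beta L_0})$. Then
\[
Z(\beta)\ge0\quad(\beta>0),\qquad Z(\beta/2)\le Ce^{c\pi^2/6\beta}Z(\beta)\quad(0<\beta\le1),
\]
where $C$ depends only on $c$.
\end{proposition}

\begin{proof}
Put $Y_\pm=L_0\pm\frac12(L_1+L_{-1})\ge0$. For $t\ge0$ the unitaries $e^{\pm itY_\pm}$ fix $\Omega$ and conjugate $M$ into itself. Borchers' commutation relations \cite{Bo}, continued analytically, give
\[
e^{-tY_\pm}\Delta^{1/4}x\Omega=\Delta^{1/4}e^{\pm itY_\pm}xe^{\mp itY_\pm}\Omega,\qquad x\in M.
\]
So $e^{-tY_\pm}$ is CP. By Trotter's formula, so is $S=e^{-\beta L_0/2}$.

Identify the Hilbert--Schmidt operators with $\cH\otimes\bar\cH$, the standard space of $M\otimes\bar M$. For $x=\sum_ib_i\otimes\bar a_i$, the inner product of $xj(x)(\Omega\otimes\bar\Omega)$ with an operator $S'$ is
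\[
\sum_{i,k}\big(b_ij(b_k)\Omega,\;S'a_ij(a_k)\Omega\big).
\]
This is non-negative if $S'$ is CP, because $(a_ij(a_k)\Omega)_{ik}$ and $(b_ij(b_k)\Omega)_{ik}$ lie in $\mathcal P_n$. By Kaplansky's theorem the vectors $xj(x)(\Omega\otimes\bar\Omega)$ are dense in the natural cone of $M\otimes\bar M$. Hence this self-dual cone contains $S$ and $\Phi S$, and $Z(\beta)=\Tr(\Phi S\cdot S)\ge0$. (This is the analogue of Godement's theorem on square-integrable positive definite functions.)

The cone is preserved by every $xj(x)$. Taking $x=a\otimes1-1\otimes\bar a$ with $a=a^*\in N$, we obtain
\begin{equation}\label{comm}
-\Tr\big(\Phi[a,S][j(a),S]\big)=\Tr\big(\Phi S[a,[j(a),S]]\big)\ge0 .
\end{equation}
Let $f=\sum f_ne^{in\vartheta}\ge0$ be smooth and supported in $I$. Put $a=\sum f_nL_n$, so that $j(a)=\sum f_{-n}L_n$. By the linear energy bounds, $aS$ and $j(a)S$ are Hilbert--Schmidt. Applying \eqref{comm} to $t^{-1}\sin(ta)$ and letting $t\to0$ shows that its left side is non-negative for this $a$ as well.

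Put $\mathcal E=\Tr(\Phi(L_0-c/24)e^{-\beta L_0})$. From $L_nS=e^{-\beta n/2}SL_n$, cyclicity of the trace and the Virasoro relations, we get
\[
\Tr(\Phi L_nSL_{-n}S)=\frac{2n\mathcal E+\frac c{12}n^3Z}{2\sinh(\beta n/2)},\qquad n\ne0 .
\]
Since $[L_n,S]=(1-e^{\beta n/2})L_nS$, the inequality becomes
\[
\sum_nf_n^2\Big(2n\mathcal E+\frac c{12}n^3Z\Big)\tanh\frac{\beta n}4\ge0 .
\]
Insert the expansion
\[
\tanh\frac{\beta n}4=\frac8\beta\sum_{l\ge0}\frac n{n^2+\nu_l^2},\qquad \nu_l=\frac{2\pi(2l+1)}\beta .
\]
Since $f*f$ vanishes near $\vartheta=0$, we have $\sum f_n^2=\sum f_n^2n^2=0$. Therefore
\[
\sum_{l\ge0}\nu_l^2\Big(\frac c{12}\nu_l^2Z-2\mathcal E\Big)\Gamma(\nu_l)\ge0,\qquad\text{where }\ \Gamma(\nu)=\sum_n\frac{f_n^2}{n^2+\nu^2}.
\]
Normalize $f_0=1$. Then $\Gamma(\nu)$ is the average of $\pi\cosh(\nu(\pi-\vartheta))/(\nu\sinh\pi\nu)$ against $f*f$. Let $f$ concentrate at $\pi/2$. By dominated convergence we may replace $\Gamma(\nu)$ by $\pi/(\nu\sinh\pi\nu)$. For $\beta\le1$ this gives
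\[
\mathcal E\le\frac c{24}\,\frac{\sum_l\nu_l^3/\sinh\pi\nu_l}{\sum_l\nu_l/\sinh\pi\nu_l}\,Z\le\Big(\frac{c\pi^2}{6\beta^2}+C'\Big)Z .
\]
Finally $\mathcal E=-Z'-\frac c{24}Z$, and we integrate from $\beta/2$ to $\beta$.
\end{proof}

\section{Extensions of the Virasoro nets $\Vir_c$ with $c>1$}

\begin{theorem}\label{big}
Let $c>1$. Every irreducible representation of $\Vir_c$ other than the vacuum has infinite dimension. The only irreducible extension of finite index, or of compact type, is $\Vir_c$ itself.
\end{theorem}

\begin{proof}
Suppose that $\rho=L(c,h)$ has finite dimension and $h>0$. Put $\lambda=\id\oplus\rho$. The inclusion $\lambda(N)\subset N$, with its minimal expectation $E$, defines an extension with $\theta=\bar\lambda\lambda\succ\rho$. It is of trace class, because $\theta$ is a finite sum of irreducibles.

By the Pimsner--Popa inequality, $E-d(\lambda)^{-2}\id$ is completely positive. So $\Phi=e_A-d(\lambda)^{-2}$ is CP by $(*)$. Proposition \ref{trace} gives
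\[
\Tr_\rho e^{-\beta L_0}\le\Tr_\theta e^{-\beta L_0}\le d(\lambda)^2\,\Tr_{\id}e^{-\beta L_0}.
\]
But for $c>1$ the ratio of the characters of $\rho$ and $\id$ is $e^{-\beta h}/(1-e^{-\beta})$, which is unbounded as $\beta\to0$. This contradiction proves the first claim.

For an extension of compact type, $\theta$ is thus a multiple of the vacuum. If the extension is irreducible, the multiplicity is one by Lemma \ref{frob}.
\end{proof}

\section{Classification of non-local extensions of the Virasoro net with $c=1$}

From now on $A=\Vir_1$. We recall some standard facts \cite{BMT,Re,RT,Ca,Xu}.

The net $F=SU(2)_1$ is completely rational and has two sectors. The group $G=SO(3)$ acts on it with $F^G=A$. The maximal torus $T$ has as fixed points the $U(1)$ current net $U$. A rotation $\tau$ that reverses the axis of $T$ acts on $U$ by charge conjugation. Let $r_p\in T$ be the rotation by $4\pi p$. For integer $k$, let $R_k$ be the spin $k$ representation of $G$ and $\chi_k$ its character.

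Write $[p]=L(1,p^2)$. The \emph{degenerate} sectors are $\sigma_k=[k]$ with $k=0,\frac12,1,\dots$. They have dimension $2k+1$ and obey the $SU(2)$ fusion rules. For integer $k$, the sector $\sigma_k$ is implemented in each $F(J)$ by a \emph{multiplet}: isometries $\psi_a$ with orthogonal ranges summing to $1$, transforming under $R_k$. Put $\varphi(\beta)=\prod_{n\ge1}(1-e^{-n\beta})$. The character of $[p]$, multiplied by $\varphi$, is $e^{-\beta p^2}$ in the non-degenerate case and $e^{-\beta k^2}-e^{-\beta(k+1)^2}$ for $\sigma_k$.

The irreducible representations of $U$ are automorphisms $\alpha_p$, $p\in\R$, of lowest weight $p^2$. The restriction $\cF_p$ of $\alpha_p$ to $A$ is $[p]$ if $p\notin\frac12\Z$, and $\bigoplus_{n\ge0}\sigma_{|p|+n}$ otherwise. For integer $k$, the endomorphism $\sigma_k$ extends to $U$ as $\bigoplus_{|m|\le k}\alpha_m$, so
\begin{equation}\label{fusion}
\sigma_k\cF_p=\bigoplus_{|m|\le k}\cF_{p+m}.
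\end{equation}
In particular, fusion with $\sigma_k$ preserves the trace class property.

We now describe the models. With a fixed charge profile inside $I$, the $\alpha_p$ and $\tau$ define an outer action of $\R\rtimes\Z_2$ on $U(I)$.

Next let $\gamma:I\to SU(2)$ be a smooth path that is constant near the two ends, with values $g_1$ and $g_2$ there. It acts on $F(I)$ by a gauge automorphism $\alpha_\gamma$. The outer class of $\alpha_\gamma$ depends only on $\pm(g_1,g_2)\in SO(4)$. This gives a homomorphism $SO(4)\to\mathrm{Out}\,F(I)$, which is injective by Lemma \ref{bimod} below. The diagonal subgroup is $G$. Let $\omega$ be the obstruction $3$-cocycle of this homomorphism. The cocycle actions lifting a finite subgroup $D$ correspond to the trivializations $\mu$ of $\omega|_D$, taken modulo coboundaries.

For $P=U$ put $G_P=\{1,\tau\}$, and for $P=F$ put $G_P=G$. If $Q$ is a crossed product of $P(I)$ by a group $D$ of the above automorphisms, then $N'\cap Q$ is a twisted group algebra of $D\cap G_P$, again by Lemma \ref{bimod}.

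\begin{theorem}\label{main}
The irreducible trace class extensions of $\Vir_1$ are exactly those given by the following inclusions.
\begin{itemize}
\item[\rm(I)] $\sigma_k(N)\subset N$, with $k=0,\frac12,1,\dots$.
\item[\rm(II)] $Ne\subset eQe$ with $Q=U(I)\rtimes D$, where $D\subset\R\rtimes\Z_2$ is a discrete subgroup containing no non-zero rational translation.
\item[\rm(III)] $Ne\subset eQe$ with $Q=F(I)\rtimes_\mu D$, where $D\subset SO(4)$ is a finite subgroup and $\mu$ trivializes $\omega|_D$.
\end{itemize}
Here $e$ is a minimal projection of $N'\cap Q$. The three families are disjoint. Complete invariants are $k$ in case {\rm(I)}, the group $D$ up to conjugation by $\tau$ in case {\rm(II)}, and the triple $(D,\mu,[e])$ up to conjugation by $G$ in case {\rm(III)}.
\end{theorem}

In (III), $[e]$ is the equivalence class of $e$ in $N'\cap Q$, that is, an irreducible projective representation of $D\cap G$. Two triples are conjugate if some isomorphism of the crossed products acts on $F(I)$ by an element of $G$ and matches the classes $[e]$.

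We prove four lemmas before the theorem. Call a bimodule $X$ over $P(I)$ \emph{admissible} if its restriction to $N$ is a representation $\pi$ of $A$. We view $X$ as a pair of commuting representations $\lambda$ of $P(I)$ and $\lambda'$ of $P(I')$.

By strong additivity, $\lambda(P(I_0))$ commutes with $\pi(A(I_0'))$ for $I_0\subset I$. As in Lemma \ref{crit}, $\lambda$ is therefore M\"obius covariant within $I$. So it extends to a representation $\tilde\lambda$ of $P$ over the universal cover of the circle, and $\tilde\lambda$ extends $\pi$.

Twisting $\lambda$ by $\alpha_\gamma$ preserves admissibility. Indeed, on intervals containing $I$ we use $\tilde\lambda\alpha_\gamma$. Any other interval misses a part of $I$, and an inner perturbation confines the variation of $\gamma$ to that part. For $s$ in $SO(4)$ or $\R\rtimes\Z_2$, let $X_s$ be $L^2(P(I))$ with its left action twisted by $s$.

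Let $X$ be admissible over $F(I)$. Let $J_t$ ($t=1,2$) be an interval containing the $t$-th endpoint of $I$ but not the other one. For a spin $k$ multiplet $\psi$ in $F(J_t\cap I')$, put
\begin{equation}\label{end}
m^t_{ab}=\lambda'(\psi_a)^*\tilde\lambda_{J_t}(\psi_b),\qquad\text{so that}\quad\tilde\lambda_{J_t}(\psi_b)=\sum_a\lambda'(\psi_a)m^t_{ab}.
\end{equation}
Two multiplets differ by a unitary of $A$, on which $\tilde\lambda$ and $\lambda'$ agree. So $m^t$ does not depend on $\psi$ or on $J_t$.

By locality, $m^t_{ab}$ commutes with $\lambda(F(I))$. The algebra $\tilde\lambda(F(J_t))$ is generated by $\lambda(F(J_t\cap I))$ and $\pi(A(J_t\cap I'))$. Shrinking $J_t$, we see that $m^t_{ab}$ also commutes with $\lambda'(F(I'))$, and that it lies in $\lambda(F(I))\vee\lambda'(F(I'))$. It is thus central in this algebra.

The matrices $m^t$ are unitary, natural in the representation of $G$, and multiplicative for tensor products. By Tannaka duality, $m^t=R_k(g_t)$ for central $G$-valued observables $g_1,g_2$. We call them the \emph{end values} of $X$. Twisting $\lambda$ by a path multiplies $g_t$ on the right by the value of the path at that end. Twisting $\lambda'$ multiplies $g_t$ on the left by the inverse of that value.

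Now let $\psi^1$ and $\psi^2$ be spin $k$ multiplets, in a real basis, localized in two intervals with disjoint closures. The isometry $v=(2k+1)^{-1/2}\sum_a\psi^1_a\psi^2_a$ is $G$-invariant. So it lies in $A(J_1)$ and in $A(J_2)$, where $J_1$ and $J_2$ join the two intervals along opposite sides of the circle. In any representation $\pi$ of $A$ put
\[
w_k=\pi_{J_1}(v)^*\pi_{J_2}(v).
\]
On an admissible bimodule over $F(I)$, take $\psi^1$ in $I$ and $\psi^2$ in $I'$. Then \eqref{end} gives
\begin{equation}\label{loop}
(2k+1)\,w_k=\sum_{a,b}(m^1_{ab})^*m^2_{ab}=\chi_k(g_1^{-1}g_2).
\end{equation}

\begin{lemma}\label{bimod}
Let $X$ be an irreducible admissible bimodule over $P(I)$.
\begin{itemize}
\item[\rm(a)] If $P=F$, then $X\cong X_s$ for a unique $s=\pm(g_1,g_2)\in SO(4)$. Its restriction to $A$ is $\bigoplus_{n\in\Z}\cF_{p+n}$, where $\operatorname{tr}(g_1^{-1}g_2)=2\cos2\pi p$.
\item[\rm(b)] If $P=U$, then either $X\cong X_s$ with $s\in\R\rtimes\Z_2$, or $X$ is invariant under twisting $\lambda$ by $\alpha_1$. Suppose that the second case holds and that $X|_A$ is of trace class, with the $\sigma_k$ occurring with bounded multiplicities. Then $X|_A$ is a sum of \emph{towers} $\bigoplus_{n\in\Z}[p+n]$ with $0<p<\frac12$.
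\end{itemize}
\end{lemma}

\begin{proof}
(a) The end values are constants, and we can make both trivial by twisting. Then \eqref{end} says that $\tilde\lambda$ agrees with $\lambda'$ at both ends, so it defines a representation of $F$ on the circle. The two sectors of $F$ are $X_{(1,1)}$ and $X_{(1,-1)}$. This gives the existence and uniqueness of $s$.

Multiplying $s$ on either side by $G$ does not change $X_s|_A$. So we may take $\gamma$ to be a path in the maximal torus starting at $1$. It acts on $U$ as $\alpha_p$, and the vacuum representation of $F$ restricts to $\bigoplus_n\alpha_n$.

(b) We have $F(I)=U(I)\rtimes_{\alpha_1}\Z$. Induce $X$ on both sides to an admissible bimodule $X_F=\bigoplus_{n,n'}X^{n,n'}$ over $F(I)$. The summands are the twists of $X=X^{0,0}$ by powers of $\alpha_1$. In a weight basis of $R_1$, the operator $m^t_{ab}$ shifts the bidegree by $(b,-a)$. Hence $m^t_{00}$ is a scalar $\cos\vartheta_t$ on $X$, and by centrality on all of $X_F$. The other entries of a rotation matrix then satisfy
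\begin{equation}\label{entries}
|m^t_{ab}|\in\Big\{\tfrac1{\sqrt2}|\sin\vartheta_t|,\ \tfrac12(1\pm\cos\vartheta_t)\Big\},\qquad(a,b)\ne(0,0).
\end{equation}
There are three possibilities.

If $|\cos\vartheta_t|<1$ for some $t$, we call $X$ \emph{generic}. Then $m^t_{01}$ is a non-zero multiple of a unitary, and it gives $X\cong X^{1,0}$.

Otherwise each $g_t$ takes values in $T$ or in $\tau T$. By \eqref{end}, at each end $\tilde\lambda$ agrees on $U$ with $\lambda'$ or with $\lambda'\tau$. If the two ends are of the same kind, then $X$ is a representation of $U$ up to twisting by $\tau$, and so $X\cong X_s$.

If the two ends are of different kinds, we call $X$ \emph{antiperiodic}. Then $\tilde\lambda$ represents the Weyl operators $W(f)$ of functions with $f(\vartheta+2\pi)=-f(\vartheta)$. They satisfy
\begin{equation}\label{weyl}
W(f)W(g)=e^{\frac i{2\pi}\int f'g}\,W(g)W(f),
\end{equation}
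with the integral taken over one turn. Choose $f$ with $f'$ supported in $I$ and $\int_If'=2\sqrt2\pi p$. Then $W(f)$ implements $\alpha_p$ on $U(I)$ and commutes with $U(I')$. So $X$ is invariant under every $\alpha_p$.

Finally, invariance under $\alpha_1$ implies $\sigma_1X|_A\cong3X|_A$. By \eqref{fusion}, the multiplicity of $[p+n]$ for $p\notin\frac12\Z$ is an affine function of $n\in\Z$. It is non-negative, hence constant. By the $SU(2)$ fusion rules, the multiplicity of $\sigma_k$ is proportional to $2k+1$ on each class of $k$ modulo $\Z$. It is bounded, hence zero.
\end{proof}

Let $B$ be a trace class extension. Then $\theta=\bigoplus_{p\ge0}n_p[p]$, and only finitely many summands lie below any given weight. For a class function $f$ on $G$ put
\[
z_f(\beta)=f(1)z_0(\beta)+\sum_{p\notin\frac12\Z}n_pf(r_p)e^{-\beta p^2},
\]
where
\[
z_0(\beta)=\sum_kn_k\big(e^{-\beta k^2}-e^{-\beta(k+1)^2}\big).
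\]

\begin{lemma}\label{pos}
There is a constant $C_0>1$ such that every continuous positive definite class function $f$ satisfies $z_f\ge0$, and $z_f(\beta/2)\le C_0z_f(\beta)$ for $\beta\le1$.
\end{lemma}

\begin{proof}
By \eqref{loop} and Lemma \ref{bimod}(a), $w_k$ acts on $[p]$ as the real scalar $\chi_k(r_p)/(2k+1)$. By covariance, this holds for any position of the two multiplets.

Given localized elements $x\in M$, place the multiplets inside $I$, on either side of their localization interval $I_0$. Then we can take $J_1\subset I$ and $J_2\subset I_0'$. So $\pi_{J_2}(v)$ commutes with $x$, and $\pi_{J_2}(v)\Omega=\pi_{J_1}(v)\Omega$. Therefore
\[
w_kx\Omega=\pi_{J_1}(v)^*x\,\pi_{J_1}(v)\Omega,
\]
and $w_k$ is CP by $(*)$.

Write $f=\sum c_k\chi_k$ with $c_k\ge0$, and apply Proposition \ref{trace} to $\Phi=\sum c_k(2k+1)w_k$. We have $z_f=\varphi Z$, and $\varphi(\beta)\sim\sqrt{2\pi/\beta}\,e^{-\pi^2/6\beta}$ as $\beta\to0$. The exponential factors cancel.
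\end{proof}

\begin{lemma}\label{rigid}
If only finitely many degenerate sectors occur in a trace class extension, then no other sectors occur.
\end{lemma}

\begin{proof}
The hypothesis gives $z_0(\beta)\le C\beta$. Let $f_\eps$ be the convolution square of the indicator of the $\eps/2$-ball of $G$, normalized by $f_\eps(1)=1$. It is a non-negative, positive definite class function supported in the $\eps$-ball. It is at least $\frac12$ on the $\eps/L$-ball, for a fixed $L>1$.

Let $p(\eps)\le\infty$ be the least non-degenerate $p$ such that $n_p\ne0$ and $r_p$ lies in the $\eps$-ball. Since $r_p\ne1$ for non-degenerate $p$, we have $p(\eps)\to\infty$ as $\eps\to0$.

Put $y=z_{f_\eps}-z_0\ge0$ and $C_1=2\log(2C_0)$. If $C_1p(\eps)^{-2}\le\beta\le1$, then Lemma \ref{pos} gives
\[
2C_0\,y(\beta)\le e^{\beta p(\eps)^2/2}y(\beta)\le y(\beta/2)\le C_0\big(z_0(\beta)+y(\beta)\big).
\]
So $y(\beta)\le z_0(\beta)$, and
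\begin{equation}\label{gap}
z_{f_\eps}(\beta)\le2C\beta\qquad\text{for }C_1p(\eps)^{-2}\le\beta\le1 .
\end{equation}
This also holds when $p(\eps)=\infty$, because then $y=0$.

We claim that $p(\eps)\ge\eps^{-2}$ for small $\eps$. We may suppose that $p(\eps)$ is always finite. Take $\beta=C_1p(\eps)^{-2}$ in \eqref{gap}, and keep only the term $p=p(\eps/L)$. This gives
\[
\exp\big(-C_1p(\eps/L)^2/p(\eps)^2\big)\le4CC_1\,p(\eps)^{-2}.
\]
Hence $p(\eps/L)/p(\eps)\to\infty$, and the claim follows. So \eqref{gap} applies with $\beta=\eps^3$.

Suppose now that a non-degenerate $[p]$ occurs, and put $g=r_p$. Write $f_\eps=\sum c_k\chi_k$, and consider the non-negative class function
\[
\tilde f(x)=\int_Gf_\eps(g^{-1}hxh^{-1})\,dh=\sum_kc_k\frac{\chi_k(g)}{2k+1}\chi_k(x).
\]
The difference $f_\eps-\tilde f$ is positive definite, so $z_{\tilde f}\le z_{f_\eps}$. The conjugacy class of $g$ has dimension two, so $\tilde f(g)\ge c'\eps^2$ with $c'>0$. With $\beta=\eps^3$ we obtain $c'\eps^2e^{-\eps^3p^2}\le2C\eps^3$. This is false for small $\eps$.
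\end{proof}

\begin{lemma}\label{current}
Let $B$ be an irreducible trace class extension in which the multiplicities of the $\sigma_k$ are bounded. Suppose that $N\subset U(I)\subset M$, with an expectation onto $U(I)$. Then $M=U(I)\rtimes D$, with $D$ as in {\rm(II)}.
\end{lemma}

\begin{proof}
The commutant of $\pi(A)$ is a product of matrix algebras. So $L^2(M)$ is a direct sum of irreducible admissible bimodules over $U(I)$. By Lemma \ref{frob}, those of the form $X_s$ occur once each and form a group $D$.

The trace class condition makes $D$ discrete. Since the multiplicities of the $\sigma_k$ are bounded, $D$ contains no non-zero rational translation. Each of the groups $1,\Z_2,\Z,\Z_2*\Z_2$ has trivial $H^2(\cdot,\mathbb T)$. So it suffices to show that no other bimodule occurs.

By Lemma \ref{bimod}(b), the other bimodules are sums of towers. Each tower has lowest weight below $\frac14$, so there are only finitely many. Let $p_1,\dots,p_l$ be their parameters.

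Put $\delta=0$ if $D$ is finite. Otherwise let $p\Z$ be the translation subgroup of $D$, with $p>0$ irrational, and put $\delta=[D:p\Z]/p$. The rotations $r_{np}$ are equidistributed in $T$, and $\int_T\chi_k=1$. So Lemma \ref{pos} gives
\begin{equation}\label{density}
0\le\lim_{\beta\to0}\sqrt{\beta/\pi}\;z_{\chi_k}(\beta)=\delta+\sum_{i=1}^l\chi_k(r_{p_i}),\qquad k=0,1,2,\dots.
\end{equation}

Suppose first that $\delta=0$. The sum equals $\sum_i\sin(2\pi(2k+1)p_i)/\sin(2\pi p_i)$, which is an almost periodic function of $k$ with mean zero. Being non-negative, it vanishes identically. Taking $k=0$ gives $l=0$.

Now let $D$ be infinite, and suppose that a generic $X$ occurs. Twist $X$ by $\alpha_q$ on the left and by $\alpha_{q'}$ on the right. By \eqref{loop}, $w_1$ acts on the twisted bimodule as
\[
\frac13\sum_{a,b}(m^1_{ab})^*m^2_{ab}\,e^{4\pi i(bq\pm aq')}.
\]
The coefficients are central and preserve the bidegree, so they are scalars. For $q,q'\in p\Z$ the twisted bimodule occurs in $L^2(M)$ and is a sum of towers. So this trigonometric polynomial takes finitely many values on a dense subset of the torus, and is therefore constant. Thus $(m^1_{ab})^*m^2_{ab}=0$ for all $(a,b)\ne(0,0)$. By \eqref{entries}, all these entries are invertible at the generic end. They must then all vanish at the other end, contradicting unitarity.

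So all the remaining bimodules are antiperiodic. For these, $g_1^{-1}g_2$ is a rotation by $\pi$, so $\chi_1(r_{p_i})=-1$. Then \eqref{density} gives $l\le\delta$.

Suppose that an antiperiodic $X$ occurs, with multiplicity $m\ge1$. If $D$ contains a reflection, then multiplication by it produces an inequivalent bimodule with the same multiplicity, in which the kinds of the two ends are exchanged. So $[D:p\Z]\,m\le l\le\delta$, that is,
\[
m\le1/p.
\]

Let $v\in M$ be a unitary implementing $\alpha_p$. Both $v$ and $j(v)$ preserve the isotypic component $X\otimes\mathbb C^m$. There they have the form
\[
v=W(f)\otimes K,\qquad j(v)=W(g)\otimes K',
\]
with unitary matrices $K,K'$. Here $f$ is as in the proof of Lemma \ref{bimod}, and $g$ is the corresponding function for $I'$. By antiperiodicity, $g$ equals the constant $\pm\sqrt2\pi p$ on $I$. So the phase in \eqref{weyl} is $e^{\pm2\pi ip^2}$.

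Since $v$ and $j(v)$ commute, we get $KK'=e^{\mp2\pi ip^2}K'K$. Taking determinants gives $mp^2\in\Z$. Hence $1\le mp^2\le p\le1/m\le1$. This forces $p=1$, whereas $p$ is irrational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} The models (I) are covered by the discussion after Lemma \ref{crit}. In (II) and (III), $L^2(Q)=\bigoplus_{s\in D}X_s$ is admissible and of trace class. The localized elements of $P(I)$ and the unitaries implementing $D$ are localized, and they generate $Q$. The projection $e$ is localized too, by strong additivity. So Lemma \ref{crit} applies to $Ne\subset eQe$, and this inclusion is irreducible.

The multiplicities of the $\sigma_k$ have finite support in (I). They are bounded with infinite support in (II), and they are unbounded in (III). So the three families are disjoint.

\emph{The degenerate part.} Let $B$ be an irreducible trace class extension. By Lemma \ref{frob}, $n_k=\dim\Hom(\iota,\iota\sigma_k)$. Let $M_d$ be the algebra generated by $N$ and these intertwiner spaces for integer $k$. It is invariant under the modular group, so there is an expectation $M\to M_d$. It contains all intertwiners between the $\iota\sigma_k$ with integer $k$.

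By Tannaka--Krein duality \cite{DY}, the spaces $\Hom(\iota,\iota\sigma_k)$ are the multiplicity spaces of an ergodic action of $G$ on an algebra $\mathcal R$. We have $M_d\cong(F(I)\otimes\mathcal R)^G$, since on both sides the products, adjoints and expectation are given by the same intertwiners. Wassermann's theorem \cite{Wa} says that every ergodic action of $G$ is induced from $\End V$, for an irreducible projective representation $V$ of a closed subgroup $H$. Hence
\[
M_d\cong(F(I)\otimes\End V)^H .
\]
The irreducible subsectors of the $\iota\sigma_k$ correspond to the irreducible projective representations of $H$ with the cocycle of $V$. Under this correspondence $\sigma_k$ acts as tensoring with $R_k$.

For integer $k$ we have $n_k=\dim(R_k\otimes\End V)^H$. This has finite support if $H=G$, and it is bounded if $\dim H=1$. The same then holds for non-integer $k$. Indeed, if $\iota\prec\iota\sigma_{k_0}$ with $k_0$ non-integer, then
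\[
n_k\le\dim\Hom(\iota\sigma_{k_0},\iota\sigma_k)=\sum_{i=|k-k_0|}^{k+k_0}n_i ,
\]
a sum over at most $2k_0+1$ integers $i$.

\emph{The case $H=G$.} By Lemma \ref{rigid}, $\theta$ is a finite sum of degenerate sectors, so the index is finite. Consider the graph of fusion with $\sigma_{1/2}$ on the irreducible subsectors of all the $\iota\sigma_k$. Their dimensions form a positive eigenvector with eigenvalue $2$, so the graph has norm at most $2$. This eigenvector is unbounded, because $\dim\End(\iota\sigma_k)\le\sum_in_i$ while $d(\iota\sigma_k)\to\infty$.

The infinite connected graphs of norm at most $2$ are $A_\infty$, $A_{\infty,\infty}$, $D_\infty$ and the infinite tadpole (cf.\ \cite{GHJ}). Only $A_\infty$ has an unbounded positive eigenvector with eigenvalue $2$. Let $\kappa$ be its extremal vertex. Then the vertices are the mutually inequivalent sectors $\kappa\sigma_k$. Since $\bar\kappa\kappa$ is a sum of degenerate sectors, it equals $\id$. So $\kappa$ is an isomorphism and $\iota=\kappa\sigma_k$ for some $k$, which is case (I).

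\emph{The case of finite $H$.} Here $M_d$ is a corner of the twisted crossed product $Q_0=(F(I)\otimes\End\ell^2(H))^H$ of $F(I)$ by $H$. The corner is cut out by a minimal projection of $N'\cap Q_0$. Since $Q_0$ is a type III factor, it is isomorphic to this corner. We thus obtain an embedding $\kappa:F(I)\to M_d$ with expectation.

The restriction $\kappa|_N$ contains $\iota$, and it is a finite sum of subsectors of the $\iota\sigma_k$ with integer $k$. Hence $\End(\kappa|_N)\subset M_d$. Since $\kappa$ is irreducible in $M_d$, it is irreducible in $M$. Moreover ${}_\kappa L^2(M)_\kappa$ is admissible and of trace class, by \eqref{fusion}.

By Lemma \ref{bimod}(a), this bimodule is a sum of bimodules $X_s$. Each $X_s$ has lowest weight at most $\frac14$, so the sum is finite. By Lemma \ref{frob}, $M=\kappa(F(I))\rtimes_\mu D$ for a finite group $D\subset SO(4)$. Since $\iota\prec\kappa|_N$, we are in case (III).

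\emph{The case $\dim H=1$.} If $H=T$, then $M_d=U(I)$. If $H=O(2)$ and $\dim V=2$, then $V$ is induced from $T$, and the elements $\mathrm{diag}(x,\tau(x))$ form a copy of $U(I)$ of index two in $M_d$. In both situations Lemma \ref{current} gives case (II).

There remains $H=O(2)$ with $\dim V=1$. Then $\iota\sigma_1$ contains a sector $\iota'$ corresponding to a two-dimensional representation of $H$. Applying the previous paragraph to the extension defined by $\iota'$, we get $M=\kappa(U(I))\rtimes D'$ with $\kappa|_N=\iota'$. Now
\[
\iota\prec\iota'\sigma_1\cong\bigoplus_{|m|\le1}\kappa\alpha_m|_N ,
\]
so $\iota\prec\kappa\alpha_m|_N$ for some $m$. Replacing $\kappa$ by $\kappa\alpha_m$ conjugates $D'$ by a translation, and we are again in case (II).

\emph{Uniqueness.} In (I) the index $(2k+1)^2$ determines $k$. Suppose that $N\subset M$ has two presentations of type (II), or two of type (III). They give isomorphisms $\kappa_i:Q_i\to M$ with $\iota\prec\kappa_i|_N$. The summands of $\kappa_i|_N$ correspond to projective representations of $D_i\cap G_P$, so they are subsectors of the $\iota\sigma_k$ with integer $k$.

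Hence the bimodule ${}_{\kappa_1}L^2(M)_{\kappa_2}$ over $P(I)$ is admissible and of trace class, and it contains the vacuum of $A$. In type (II) its degenerate multiplicities are also bounded. By Lemma \ref{bimod}, an irreducible summand containing the vacuum must be $X_g$ with $g\in G_P$.

By Lemma \ref{frob}, $\kappa_1$ and $\kappa_2$ then agree on $P(I)$ up to $g^{\pm1}$ and an inner automorphism of $M$. This yields an isomorphism $Q_1\to Q_2$ acting on $P(I)$ by an element of $G_P$. It matches $[e_1]$ with $[e_2]$, since both classes describe the subsector $\iota$. Conversely, such an isomorphism clearly identifies the two extensions.

In (II) the class $[e]$ carries no information. If $\tau\notin D$ then $e=1$. If $\tau\in D$, the two choices of $e$ are exchanged by the dual automorphism given by the sign character of $D$.
\end{proof}

\begin{corollary}\label{local}
Every local conformal net with $c=1$ is isomorphic to one of the following: $SU(2)_1^H$ for a closed subgroup $H\subset SO(3)$, a lattice net $U(1)_{2n}$, or the $\Z_2$-orbifold of such a lattice net.
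\end{corollary}

\begin{proof}
Such a net $B$ is an extension of $\Vir_1$, and it is of trace class by the theorem of Henriques and Tener \cite[Thm.\ B]{HT}. If no degenerate sector other than the vacuum occurs in $B$, then $B=\Vir_1$ by Lemma \ref{rigid} and the uniqueness of the vacuum vector. This is Xu's spectrum condition. By \cite[Thm.\ 4.6]{Xu}, every net satisfying it is in the list.
\end{proof}

\begin{remark}
The class $[\omega]\in H^4(BSO(4),\Z)$ is, up to sign, the Euler class. It vanishes on $G$, so it is a multiple of the Euler class by the Gysin sequence. For the cyclic group generated by $\alpha_{1/n}$, the Weyl relations give the Connes obstruction $e^{\pm2\pi i/n}$. So the multiple is prime to every $n$. The groups in (III) are therefore the finite subgroups of $SO(4)$ with vanishing Euler class. For each of them, the trivializations $\mu$ form a torsor over $H^2(D,\mathbb T)$.
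\end{remark}

\begin{remark}\label{wild}
Without the trace class condition the theorem fails. Lemma \ref{crit} gives an irreducible extension for every twisted crossed product of $U(I)$ by a countable subgroup of $\R$. It also gives one for the crossed product of $F(I)$ by any countable free subgroup of $SO(4)$ that meets $G$ trivially.

On the other hand, an irreducible extension of compact type is automatically of trace class, since $n_k\le(2k+1)^2$ by \cite{ILP}. Here we use that non-degenerate sectors have infinite dimension, which follows from the argument of Theorem \ref{big}.
\end{remark}

\section{The canonical endomorphism}

We finally describe the vacuum Hilbert space of each extension as a representation of $\Vir_1$. In case (I) it is $\sigma_k^2$. In the other cases it is the range of $e\,j(e)$ in $\bigoplus_{s\in D}X_s$, and Lemma \ref{bimod} computes the summands.

In the table, $p>0$ is irrational, and $\cF_0^+=\sigma_0\oplus\sigma_2\oplus\sigma_4\oplus\cdots$. For $s=\pm(g_1,g_2)$, the number $p_s$ is defined by $2\cos2\pi p_s=\operatorname{tr}(g_1^{-1}g_2)$. The rows of type II list each isomorphism class exactly once.

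\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|l||l}
type & invariant & $\theta$\\ \hline
I & $k$ & $\sigma_0\oplus\sigma_1\oplus\dots\oplus\sigma_{2k}$\\
II & $\{1\}$ & $\cF_0$\\
II & $\langle\tau\rangle$ & $\cF_0^+$\\
II & $\langle\alpha_q\tau\rangle$, $q>0$ & $\cF_0\oplus\cF_q$\\
II & $\langle\alpha_p\rangle$ & $\bigoplus_{n\in\Z}\cF_{np}$\\
II & $\langle\alpha_p,\tau\rangle$ & $\cF_0^+\oplus\bigoplus_{n>0}\cF_{np}$\\
II & $\langle\alpha_p,\alpha_q\tau\rangle$, $0<q\le p/2$ & $\bigoplus_{n\in\Z}(\cF_{np}\oplus\cF_{q+np})$\\
III & $(D,\mu,[e])$ & $e\,j(e)\bigoplus_{s\in D}\bigoplus_{n\in\Z}\cF_{p_s+n}$
\end{tabular}

\medskip
{\bf Table 5.1.} The dual canonical endomorphisms for $c=1$.
\end{center}

The canonical endomorphism alone is not a complete invariant. The groups $\langle\alpha_{p/2}\rangle$ and $\langle\alpha_p,\alpha_{p/2}\tau\rangle$ give the same $\theta$, but by Theorem \ref{main} the extensions are not isomorphic.

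\end{document}
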